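\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf A Demailly-P\u{a}un Theorem for $m$-Positivity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1ex}

\noindent{\small{\bf Abstract.} We determine the cohomological content of $m$-positivity on compact K\"ahler manifolds. A $(1,1)$-class $\alpha$ is $m$-positive, uniformly with respect to all the K\"ahler metrics in a class $\kappa$, if and only if $\int_V\alpha^j\kappa^{d-j}>0$ for every irreducible subvariety $V$ of dimension $d\geq m$ and every $1\leq j\leq d-m+1$. We prove that the same inequalities characterise the solvability of the complex Hessian equation of order $n-m+1$, as conjectured by Murakami. We also show that, for $1<m<n$, $m$-positivity with respect to a single K\"ahler metric admits no cohomological characterisation. The sufficiency of the inequalities rests on a Morse-type inequality on the product of the manifold by a torus. Their necessity is proved by constructing rapidly oscillating K\"ahler metrics.}

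\section{Introduction}\label{section:introd}

Throughout the paper, $X$ is a connected compact K\"ahler manifold with $\dim_\C X=n$, $m\in\{1,\dots,n\}$, $\kappa$ is a K\"ahler class and $\alpha\in H^{1,1}(X,\R)$. We study the following properties.

\begin{Def}\label{Def:main} (i)\, The class $\alpha$ is {\bf $m$-positive with respect to a K\"ahler metric $\omega$} if it contains a $C^\infty$ form whose eigenvalues $\lambda_1\leq\dots\leq\lambda_n$ with respect to $\omega$ satisfy $\lambda_1+\dots+\lambda_m>0$ at every point.

(ii)\, The class $\alpha$ is {\bf $m$-positive with respect to the K\"ahler class $\kappa$} if there exists $\eps>0$ such that $\alpha-\eps\kappa$ is $m$-positive with respect to every K\"ahler metric $\omega\in\kappa$.
\end{Def}

Property (i) says that some $a\in\alpha$ makes $a\wedge\omega^{m-1}$ strongly positive. It is the global form of the strict $m$-plurisubharmonicity studied in [Die06], [Ver10] and [HL13]. It is also the hypothesis of the vanishing theorems and of the global regularisation theorem of Dinew and Popovici [DP25a], who went on to study cohomological versions of it in [DP25b].

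When $m=1$, both properties mean that $\alpha$ is a K\"ahler class, and the theorem of Demailly and P\u{a}un [DPa04] detects this by intersection numbers. When $m=n$, they mean that $\int_X\alpha\,\kappa^{n-1}>0$. Our main result covers every $m$.

\begin{The}\label{The:main} The following statements are equivalent.

\vspace{1ex}

(i)\, The class $\alpha$ is $m$-positive with respect to $\kappa$.

\vspace{1ex}

(ii)\, For every irreducible analytic subset $V\subset X$ of dimension $d\geq m$,
\begin{equation}\label{eqn:numerical}
\int_V\alpha^j\,\kappa^{d-j}>0,\qquad j=1,\dots,d-m+1.
\end{equation}

(iii)\, For every such $V$ and every $t\geq0$, one has $\int_V(\alpha+t\kappa)^{d-m+1}\kappa^{m-1}>0$.

\vspace{1ex}

(iv)\, For {\bf some} K\"ahler metric $\omega\in\kappa$, there is a $C^\infty$ form $a\in\alpha$ such that $a^j\wedge\omega^{n-j}>0$ on $X$ for $j=1,\dots,n-m+1$.

\vspace{1ex}

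(v)\, For {\bf every} K\"ahler metric $\omega\in\kappa$, there is such a form $a$.
\end{The}

For a fixed metric and $1<m<n$, the pointwise condition in (iv) is strictly stronger than $m$-positivity. This is the difference between $(n-m+1)$-subharmonic and $m$-plurisubharmonic functions, see [Din22]. Theorem \ref{The:main} says that the difference disappears when the metric runs through its class. In particular, a condition that is linear in $a$ forces the inequalities (\ref{eqn:numerical}), whose degree in $\alpha$ goes up to $n-m+1$.

We give three consequences, proved in $\S$\ref{subsection:end}. The first concerns the complex Hessian equation.

\begin{Cor}\label{Cor:Hessian} Let $k=n-m+1$, let $\omega\in\kappa$ be a K\"ahler metric and let $\mu>0$ be a $C^\infty$ volume form with $\int_X\mu=\int_X\alpha^k\kappa^{n-k}$. The problem
$$a^k\wedge\omega^{n-k}=\mu,\qquad a^j\wedge\omega^{n-j}>0\quad(1\leq j\leq k),$$
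has a $C^\infty$ solution $a\in\alpha$ if and only if the inequalities (\ref{eqn:numerical}) hold.
\end{Cor}

The second makes the hypothesis of the results of [DP25a] checkable by intersection theory.

\begin{Cor}\label{Cor:vanishing} Suppose that (\ref{eqn:numerical}) holds.

(a)\, If $\alpha=c_1(L)$ for a holomorphic line bundle $L$, then $H^l(X,K_X\otimes L)=0$ for all $l\geq m$.

(b)\, For every K\"ahler metric $\omega\in\kappa$, every current in $\alpha$ that is $m$-semi-positive with respect to $\omega$ is a weak limit of $C^\infty$ forms in $\alpha$ with the same property.
\end{Cor}

The third explains why the metric must be allowed to vary. Tosatti and Weinkove [TW17] asked for a cohomological criterion for the existence of $u$ with $(a+\ddb u)\wedge\omega^{n-2}>0$, which is the case $m=n-1$ of Definition \ref{Def:main}(i). There is none when $n\geq3$.

\begin{Cor}\label{Cor:dependence} Let $1<m<n$. On every complex torus of dimension $n$, there are two cohomologous K\"ahler metrics and a class that is $m$-positive with respect to the first but not with respect to the second.
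\end{Cor}

Numerical criteria for Hessian-type equations were conjectured by Sz\'ekelyhidi [Sze18]. The equivalence of (iii) and (v) was conjectured by Murakami [Mur24]. Criteria of this kind were proved by Chen [Che21] and Song [Son20] for the $J$-equation, and by Datar and Pingali [DaP21] for generalised Monge-Amp\`ere equations on projective manifolds. In those results the unknown form is positive definite. The closest results on (iii)$\implies$(v) that we know of are a criterion with uniform inequalities on projective manifolds [CNX26] and the case of K\"ahler threefolds [FYZ26]. We quote these two preprints from memory, and nothing below depends on them. We know of no earlier form of the implication (i)$\implies$(iv) for $1<m<n$.

In $\S$\ref{section:sufficiency}, we prove (iii)$\implies$(v). The induction on subvarieties follows [DPa04], and the gluing of local convolutions follows [BK07], [Che21] and [Son20]. The difficulty is that the potentials of the natural currents need not be quasi-plurisubharmonic, so Siu's theorem says nothing about their singularities. We remove it by solving Hessian equations on the product by a torus of dimension $m-1$. The extra eigenvalues force a lower bound on all the others.

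In $\S$\ref{section:necessity}, we prove (i)$\implies$(iv). We make the metric oscillate in one direction at a time, using the laminates of the calculus of variations (see e.g. [MS03]). The key point is Proposition \ref{Prop:stable}: a cone of $m$-semi-positive forms that survives all these oscillations lies in the closure of the cone of (iv). A technical regularisation lemma is deferred to the Appendix ($\S$\ref{section:Appendix}).

\section{Preliminaries}\label{section:prelim}

\subsection{Cones of Hermitian forms}

We identify real $(1,1)$-forms on a $d$-dimensional complex vector space with Hermitian forms. If $g>0$, we write $\lambda(a,g)=(\lambda_1\leq\dots\leq\lambda_d)$ for the eigenvalues of $a$ with respect to $g$. For a symmetric set $S\subset\R^d$, the notation $a\in S(g)$ means $\lambda(a,g)\in S$. We denote by $\sigma_j$ the elementary symmetric functions and by $(\lambda|l)$ the vector $\lambda$ with its $l$-th coordinate deleted. Put
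$$\Gamma_j=\{\sigma_1>0,\dots,\sigma_j>0\}\subset\R^d\quad(1\leq j\leq d),\qquad \Gamma_j=\R^d\quad(j\leq0).$$
The two cones of interest are $G_m=\Gamma_{d-m+1}$ and, for $d\geq m$, the cone $P_m$ on which all the sums of $m$ distinct coordinates are positive. A class is called {\bf $G_m$-positive with respect to $\omega$} if it contains a $C^\infty$ form lying in $G_m(\omega)$ at every point. This is the condition in (iv) and (v).

We use the following classical facts ([Gar59], [CNS85]), for $1\leq j\leq d$.

\vspace{1ex}

(F1)\, $\Gamma_j(g)$ is an open convex cone, stable under the addition of semi-positive forms. The closure $\overline\Gamma_j$ is defined by $\sigma_1,\dots,\sigma_j\geq0$. A point of $\overline\Gamma_j$ at which $\sigma_j>0$ lies in $\Gamma_j$.

(F2)\, If $\lambda\in\Gamma_j$, then $(\lambda|l)\in\Gamma_{j-1}$. If $\mu\in\Gamma_{j-1}\subset\R^{d-1}$, then $(\mu,R)\in\Gamma_j$ for large $R$.

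(F3)\, If $a\in\Gamma_j(g)$, the polynomial $t\mapsto(a-tg)^j\wedge g^{d-j}$ has $j$ positive roots. If $t_1$ is the smallest one, then $a-t_1g\in\overline\Gamma_j(g)$.

(F4)\, If $b\in\Gamma_j(g)$, then $b^{j-1}\wedge g^{d-j}$ is positive definite, and $a\wedge b^{j-1}\wedge g^{d-j}\geq0$ for all $a\in\overline\Gamma_j(g)$.

\vspace{1ex}

By (F2), deleting a coordinate preserves $G_m$. Deleting $d-m$ of them shows that $G_m\subset P_m$. By the interlacing of eigenvalues, both conditions pass to subspaces of dimension $\geq m$.

\begin{Lem}\label{Lem:metric} (a)\, Let $\pi:W\to W'$ be linear, with $\dim W=d\leq\dim W'$. Let $a$ and $g>0$ be forms on $W'$ with $a\leq Rg$, and let $\theta>0$ be a form on $W$. Then $\lambda_l(\pi^\star a+R\theta,\pi^\star g+\theta)\geq\lambda_l(a,g)$ for all $l\leq d$.

(b)\, If $0<g'\leq g$ and $a\geq-Cg$, then $\lambda_l(a+C(g-g'),g')\geq\lambda_l(a,g)$ for all $l$.
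\end{Lem}

\begin{proof} The inequality $\lambda_l(a,g)\geq s$ means that $a-sg$ has at most $l-1$ negative eigenvalues. This property is preserved by pulling back and by adding a semi-positive form. Take $s=\lambda_l(a,g)$ and apply this to $\pi^\star(a-sg)+(R-s)\theta$ in (a), and to $(a-sg)+(C+s)(g-g')$ in (b).
\end{proof}

\subsection{Subvarieties}\label{subsection:subvarieties}

Fix a K\"ahler metric $\omega\in\kappa$ and an analytic subset $V\subset X$ of dimension $d$. Let $Z_V$ be the union of the singular locus of $V$ and of its components of dimension $<d$. Put $V^\circ=V\setminus Z_V$.

By Hironaka's theorem, there are a compact manifold $M$ of pure dimension $d$ and a holomorphic map $\pi:M\to V$ such that $E=\pi^{-1}(Z_V)$ is a normal crossing divisor and $\pi$ identifies $M\setminus E$ with $V^\circ$. We obtain $M$ as a strict transform under blow-ups of $X$ with smooth centres. Hence (see [DPa04, $\S3$]) it carries a K\"ahler metric $\theta$ such that
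\begin{equation}\label{eqn:theta}
\theta=\pi^\star\omega+\ddb\psi\quad\mbox{on }M\setminus E.
\end{equation}
Here $\psi\leq-1$ is smooth on $M\setminus E$. Wherever $E=\{z_1\cdots z_p=0\}$, it equals $\sum_{l\leq p}c_l\log|z_l|^2$ plus a smooth function, with $c_l>0$. If $V$ is smooth of pure dimension, we take $M=V$, $E=\emptyset$ and $\psi=-1$.

Let $\rho_V\in C^\infty(X)$ be obtained by gluing, with a partition of unity, the sums of the squared moduli of local generators of the ideal of $V$. At every point of $V$, we have $\rho_V=0$ and $\ddb\rho_V\geq0$. At a point of $V^\circ$, the kernel of $\ddb\rho_V$ is the tangent space of $V$.

\begin{Lem}\label{Lem:normal} Let $a$ be a $C^\infty$ real $(1,1)$-form on $X$. Suppose that $a\in G_m(\omega)$ at the points of $Z_V$ and that $a_{|V^\circ}\in G_m(\omega_{|V^\circ})$. Then, for large $N$, we have $a+N\ddb\rho_V\in G_m(\omega)$ at every point of $V$.
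\end{Lem}

\begin{proof} At a point of $V^\circ$, as $N\to\infty$, $d$ eigenvalues tend to those of $a_{|V^\circ}$ and the others tend to $+\infty$. By (F2), the condition holds there for large $N$. So the open subsets of $V$ on which it holds increase with $N$ and cover the compact set $V$.
\end{proof}

We shall also use the regularised maximum of finitely many smooth functions [Dem97, I.5.18]. Its complex Hessian is a convex combination of their Hessians plus a semi-positive form. It therefore preserves the condition $\chi+\ddb F\in G_m(\omega)$, for any fixed form $\chi$.

\section{Sufficiency of the numerical conditions}\label{section:sufficiency}

\subsection{A Morse-type inequality with quasi-plurisubharmonic potentials}

We use the following solution of the complex Hessian equation. It is due to Dinew and Ko\l{}odziej [DK17] when the two forms coincide, and to Sz\'ekelyhidi [Sze18] in general.

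\begin{The}[{[DK17], [Sze18]}]\label{The:Hessian} Let $(Y,\widehat\omega)$ be a connected compact K\"ahler manifold of dimension $N$. Let $\widehat\chi\in\Gamma_k(\widehat\omega)$ be a closed $C^\infty$ form and let $\mu>0$ be a $C^\infty$ volume form. There exist $B>0$ and $u\in C^\infty(Y)$ such that $a=\widehat\chi+\ddb u$ lies in $\Gamma_k(\widehat\omega)$ and $a^k\wedge\widehat\omega^{N-k}=B\mu$.
\end{The}

Fix a flat torus $(\T,\omega_\T)$ of dimension $m-1$. For $(1,1)$-classes $\xi,\zeta$ on a connected compact K\"ahler manifold $M$ of dimension $d\geq m$, and for $c>0$, set
$$\tau_c(\xi,\zeta)=\frac{\int_{M\times\T}(\xi+c\,\omega_\T)^d\,(\zeta+\omega_\T)^{m-1}}{d\int_{M\times\T}(\xi+c\,\omega_\T)^{d-1}(\zeta+\omega_\T)^m}.$$
Both integrals are polynomials in $c$ of degree at most $m-1$. If $\int_M\xi^{d-m}\zeta^m>0$, comparing their leading coefficients gives
\begin{equation}\label{eqn:tau-limit}
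\lim_{c\to\infty}\tau_c(\xi,\zeta)=\frac{\int_M\xi^{d-m+1}\zeta^{m-1}}{(d-m+1)\int_M\xi^{d-m}\zeta^m}.
\end{equation}
We write $T_{ac}$ for the absolutely continuous part of a current $T$ of order zero.

\begin{Prop}\label{Prop:Morse} Let $\omega$ be a K\"ahler metric and $\chi$ a closed $C^\infty$ real $(1,1)$-form on $M$. Suppose that $(\lambda(\chi,\omega),c,\dots,c)\in G_m\subset\R^{d+m-1}$ at every point, and let $0\leq\tau\leq\tau_c([\chi],[\omega])$. Then there is a quasi-plurisubharmonic function $u$ such that $T=\chi-\tau\omega+\ddb u$ satisfies
$$T\geq-(m-1)c\,\omega\qquad\mbox{and}\qquad T_{ac}\in\overline G_m(\omega)\quad\mbox{almost everywhere}.$$
\end{Prop}

\begin{proof} On $Y=M\times\T$, put $\widehat\chi=\chi+c\,\omega_\T$ and $\widehat\omega=\omega+\omega_\T$. Since $\dim Y=d+m-1$, the cone $G_m$ on $Y$ is $\Gamma_d$. So $\widehat\chi\in\Gamma_d(\widehat\omega)$.

Let $\mathcal C$ be the cone of continuous real forms $\Omega$ of bidimension $(1,1)$ on $Y$ such that, at every point, $a\wedge\Omega\geq0$ for all $a\in\Gamma_d(\widehat\omega)$. The form $\widehat\omega^{d+m-2}$ is an interior point of $\mathcal C$. Indeed, either $\dim Y=1$, or $d\geq2$ and $|\lambda|\leq\sigma_1(\lambda)$ on $\overline\Gamma_d$. We claim that
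\begin{equation}\label{eqn:dual}
\int_Y(\widehat\chi-\tau\widehat\omega)\wedge\Omega\geq0\qquad\mbox{for every $C^\infty$ form $\Omega\in\mathcal C$ with $\partial\bar\partial\Omega=0$}.
\end{equation}
The argument is that of Chiose [Chi16] and Popovici [Pop16], adapted to the Hessian equation (compare [Xia21]). By adding a small multiple of $\widehat\omega^{d+m-2}$ to $\Omega$, we may assume that $\mu:=\widehat\omega\wedge\Omega>0$. Theorem \ref{The:Hessian} gives $a\in[\widehat\chi]$ in $\Gamma_d(\widehat\omega)$ with $a^d\wedge\widehat\omega^{m-1}=B\mu$. Put $\mu'=a^{d-1}\wedge\widehat\omega^m>0$. The roots $t_1\leq\dots\leq t_d$ in (F3) satisfy $\sum1/t_l=d\,\mu'/(B\mu)$. Hence $t_1\geq B\mu/(d\,\mu')$, and $a\wedge\Omega\geq t_1\mu$. By the Cauchy-Schwarz inequality,
$$\int_Y\widehat\chi\wedge\Omega=\int_Ya\wedge\Omega\geq\frac Bd\int_Y\Big(\frac\mu{\mu'}\Big)\,\mu\geq\frac{B\int_Y\mu}{d\int_Y\mu'}\int_Y\mu=\tau_c([\chi],[\omega])\int_Y\widehat\omega\wedge\Omega.$$
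This proves (\ref{eqn:dual}).

We now argue as in Lamari's lemma [Lam99]. The space of smooth $\partial\bar\partial$-closed forms contains an interior point of $\mathcal C$. By the Hahn-Banach theorem, the functional in (\ref{eqn:dual}) extends from this space to a current $\widehat T$ of order zero that is non-negative on $\mathcal C$. By the duality between Bott-Chern and Aeppli cohomology, $\widehat T-\widehat\chi+\tau\widehat\omega$ is $\partial\bar\partial$-exact. Averaging over the translations of $\T$, we may assume that
$$\widehat T=(\chi-\tau\omega+\ddb u)+(c-\tau)\,\omega_\T=T+(c-\tau)\,\omega_\T$$
for a real distribution $u$ on $M$.

The density of $\widehat T$ with respect to its trace measure lies in $\overline G_m(\widehat\omega)\subset\overline P_m(\widehat\omega)$. So its trace along any field of $m$-planes is non-negative. Take the planes spanned by the tangent space of $\T$ and a unit vector tangent to $M$. We get $T+(m-1)(c-\tau)\omega\geq0$, so $u$ is quasi-plurisubharmonic. Finally, $\widehat T_{ac}\in\overline G_m(\widehat\omega)$ almost everywhere, and restriction to the tangent space of $M$ gives $T_{ac}\in\overline G_m(\omega)$.
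\end{proof}

\subsection{The induction on subvarieties}

\begin{The}\label{The:nef-to-positive} Let $\omega\in\kappa$ be a K\"ahler metric. Suppose that $\alpha+\eps\kappa$ is $G_m$-positive with respect to $\omega$ for every $\eps>0$. Suppose also that $\int_V\alpha^{d-m+1}\kappa^{m-1}>0$ for every irreducible analytic subset $V$ of dimension $d\geq m$. Then $\alpha$ is $G_m$-positive with respect to $\omega$.
\end{The}

\begin{proof} Fix a $C^\infty$ form $\chi\in\alpha$. We prove the following statement for every analytic subset $V\subset X$, by induction on $d=\dim V$:

\vspace{1ex}

$(\star_V)$\, {\it there is $\varphi\in C^\infty(X)$ such that $\chi+\ddb\varphi\in G_m(\omega)$ at every point of $V$.}

\vspace{1ex}

\noindent The theorem is $(\star_X)$, and $(\star_\emptyset)$ is trivial. If $d<m$, the condition on $V^\circ$ in Lemma \ref{Lem:normal} is void, so $(\star_V)$ follows from $(\star_{Z_V})$. Let $d\geq m$, and use the notation of $\S$\ref{subsection:subvarieties}.

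\vspace{1ex}

{\bf Step 1: a current on the resolution.} On each $d$-dimensional component of $V$, consider the ratio in (\ref{eqn:tau-limit}) for $\xi=\alpha+\eps\kappa$ and $\zeta=\kappa$. As $\eps\searrow0$, its numerator has a positive limit, while its denominator is positive and bounded. So we can fix $\tau>0$ and $0<\eps<\tau/4$ such that the ratio exceeds $\tau$ on every component.

Choose $a=\chi+\eps\omega+\ddb\varphi_0\in G_m(\omega)$ on $X$, and $R>0$ with $a\leq R\omega$. For $\delta>0$, set
$$\omega_\delta=\pi^\star\omega+\delta\theta,\qquad\chi_\delta=\pi^\star a+R\delta\theta.$$
By Lemma \ref{Lem:metric}(a), the eigenvalues of $\chi_\delta$ with respect to $\omega_\delta$ dominate the $d$ smallest eigenvalues of $a$. The latter range over a compact subset of $G_m\subset\R^d$. By (F2), the pair $(\chi_\delta,\omega_\delta)$ satisfies the hypothesis of Proposition \ref{Prop:Morse} for all $c\geq c_0$, where $c_0$ is {\it independent of $\delta$}.

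Using (\ref{eqn:tau-limit}), fix $c\geq c_0$ such that $\tau_c(\pi^\star[a],\pi^\star\kappa)$ is defined and exceeds $\tau$ on every component of $M$. Put $C=(m-1)c$. Then fix $\delta$ so small that
$$\tau_c([\chi_\delta],[\omega_\delta])>\tau\quad\mbox{on every component},\qquad\delta(R+C)\leq\tau/4.$$
We obtain a current $T=\chi_\delta-\tau\omega_\delta+\ddb u\geq-C\omega_\delta$ on $M$ with $T_{ac}\in\overline G_m(\omega_\delta)$.

\vspace{1ex}

{\bf Step 2: local regularisation.} Apply Lemma \ref{Lem:regularisation} to $T$, with the loss $\tau/2$. It gives a finite open cover $(B_l)$ of $M$, a constant $\nu>0$, a nowhere dense analytic set $\Sigma\subset M$ and smooth functions $f_{l,r}$ for small $r>0$. The forms
$$b_l=\chi_\delta-\frac\tau2\,\omega_\delta+\ddb f_{l,r}$$
lie in $\overline G_m(\omega_\delta)$ and are $\geq-C\omega_\delta$ on $B_l$. By Lemma \ref{Lem:metric}(b), $b_l+C\delta\theta\in\overline G_m(\pi^\star\omega)$ on $B_l\setminus E$. Set
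$$F_l=\varphi_0\circ\pi+\frac\tau4\,\psi+f_{l,r}.$$
From (\ref{eqn:theta}) and the choice of $\delta$, we get
$$\pi^\star\chi+\ddb F_l\geq b_l+C\delta\theta+\Big(\frac\tau4-\eps\Big)\pi^\star\omega.$$
Hence $\pi^\star\chi+\ddb F_l\in G_m(\pi^\star\omega)$ on $B_l\setminus E$.

\vspace{1ex}

{\bf Step 3: gluing.} The analytic set $Z=Z_V\cup\pi(\Sigma)$ has dimension $<d$. By induction, there are $\varphi\in C^\infty(X)$ and an open neighbourhood $U$ of $Z$ on which $\chi+\ddb\varphi\in G_m(\omega)$. On $U'=\pi^{-1}(U)$, put
$$F_0=\varphi\circ\pi+\frac\nu2\log r.$$
Then $\pi^\star\chi+\ddb F_0\in G_m(\pi^\star\omega)$ on $U'\setminus E$. The compact set $K=M\setminus U'$ misses $\Sigma\cup E$. For small $r$, part (c) of Lemma \ref{Lem:regularisation} gives $f_{l,r}\geq(\nu/3)\log r$ on $K\cap\overline B_l$. Decreasing $r$ further, we have the following.

\begin{itemize}
\item If $x\in\partial U'$ and $x\in B_l$, then $F_l(x)\geq(\nu/3)\log r-O(1)>F_0(x)$.
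\item If $x\in\partial B_l\setminus E$ and $f_{l,r}(x)\geq\nu\log r$, then $F_p(x)>F_l(x)$ for some $p$ with $x\in B_p$. This is part (b) of the lemma.
\item If $x\in\partial B_l\setminus E$ and $f_{l,r}(x)<\nu\log r$, then $x\in U'$ and $F_l(x)\leq\nu\log r+O(1)<F_0(x)$.
\end{itemize}

Fix such an $r$. Since $\psi\to-\infty$ along $E$, we also have $F_0>F_l+1$ near $E$ for all $l\neq0$. So the regularised maximum $F$ of $F_0$ and the $F_l$, taken with a small enough parameter, is smooth on $M$. It equals $F_0$ near $E$, and $\pi^\star\chi+\ddb F\in G_m(\pi^\star\omega)$ on $M\setminus E$.

View $F$ as a function on $V^\circ$. It extends to a $C^\infty$ function on $X$ that equals $\varphi+(\nu/2)\log r$ near $Z_V$. Lemma \ref{Lem:normal}, applied to $\chi+\ddb F$, now gives $(\star_V)$.
\end{proof}

\begin{Cor}\label{Cor:ii-v} Statements (ii), (iii), (iv) and (v) of Theorem \ref{The:main} are equivalent, and they imply (i).
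\end{Cor}

\begin{proof} Clearly (v)$\implies$(iv). A form in $G_m(\omega)$ restricts on $V^\circ$ to a form in $\Gamma_{d-m+1}$, so (iv)$\implies$(ii). The binomial formula gives (ii)$\implies$(iii).

Assume (iii) and fix $\omega\in\kappa$. The set of $t\geq0$ for which $\alpha+t\kappa$ is $G_m$-positive with respect to $\omega$ is a non-empty half-line, open in $[0,\infty)$. It contains its infimum by Theorem \ref{The:nef-to-positive}. So it contains $0$, which proves (v).

Finally, if $\alpha$ satisfies (iv), so does $\alpha-\eps\kappa$ for a small $\eps>0$. Then $\alpha-\eps\kappa$ satisfies (v), and $G_m\subset P_m$ gives (i).
\end{proof}

\section{Necessity of the numerical conditions}\label{section:necessity}

\subsection{Stable cones}

By a {\it pair} we mean two Hermitian forms $(a,g)$ on $\C^d$ with $g>0$. A {\it splitting} of $(a,g)$ is a decomposition into pairs
$$(a,g)=w\,(a_1,g_1)+(1-w)\,(a_2,g_2),\qquad0<w<1,$$
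in which $a_1-a_2$ and $g_1-g_2$ are real multiples of one and the same form $i\xi\wedge\bar\xi$, with $\xi\in(\C^d)^\star\setminus\{0\}$. The pairs $(a_1,g_1)$ and $(a_2,g_2)$ are its {\it endpoints}.

\begin{Def} A closed symmetric set $S\subset\R^d$ is {\bf stable} if it has the two properties below.

(a)\, It is preserved by positive dilations and by the addition of vectors with non-negative coordinates.

(b)\, Whenever $a\in S(g)$, every splitting of $(a,g)$ has an endpoint with $a_l\in S(g_l)$.
\end{Def}

\begin{Prop}\label{Prop:stable} Let $d\geq m$. Every stable set $S\subset\overline P_m$ is contained in $\overline G_m$.
\end{Prop}

\begin{proof} We use induction on $d$. For $d=m$, the two cones coincide. Let $d>m$ and $k=d-m+1\geq2$.

\vspace{1ex}

{\bf Step 1: the projected cone.} Let $S'\subset\R^{d-1}$ be the closure of the image of $S$ under the deletion of a coordinate. It is closed, symmetric, contained in $\overline P_m$, and satisfies (a). To check (b), let $a\in S'(g)$ and consider a splitting of $(a,g)$. For every $\eps>0$, property (a) of $S$ gives $R$ such that $(a+\eps g)\oplus R\in S(g\oplus1)$. This pair splits with endpoints $((a_l+\eps g)\oplus R,\,g_l\oplus1)$. Hence $a_l+\eps g\in S'(g_l)$ for $l=1$ or $l=2$, and we let $\eps\to0$.

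By induction, $S'\subset\overline\Gamma_{k-1}$. Since $\sum_l\sigma_j(\lambda|l)=(d-j)\sigma_j(\lambda)$, the functions $\sigma_1,\dots,\sigma_{k-1}$ are non-negative on $S$. It remains to show that $\sigma_k\geq0$ on $S$.

\vspace{1ex}

{\bf Step 2: a minimal counterexample.} Suppose that the closed set $\Xi=\{\lambda\in S\mid\sigma_k(\lambda)\leq-1\}$ is not empty. Since $m<d$, all the coordinates of a point of $\overline P_m$ are at most $\sigma_1$. So $\sigma_1$ is non-negative and proper on $\overline P_m$, and it attains its minimum over $\Xi$ at some $\lambda$. The coordinates of $\lambda$ are not all equal, since otherwise they would be non-negative.

The numbers $\sigma_{k-1}(\lambda|l)$ are non-negative by Step 1. They are not all zero, because $k\sigma_k(\lambda)=\sum_l\lambda_l\sigma_{k-1}(\lambda|l)$. Choose a unit vector $v\in\C^d$ with no zero coordinate. It is not an eigenvector of $\mbox{diag}(\lambda)$. In a suitable orthonormal basis ending with $v$, this matrix becomes
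$$a=\begin{pmatrix}\mbox{diag}(\mu)&b\\ b^\star&s\end{pmatrix},\qquad b\neq0.$$
The characteristic polynomial of the upper left block is $\sum_l|v_l|^2\prod_{p\neq l}(t-\lambda_p)$. Thus $\sigma_j(\mu)=\sum_l|v_l|^2\sigma_j(\lambda|l)$ for all $j$, and $\mu\in\Gamma_{k-1}$ by (F1). By (F2), the number
$$q_0=\frac{\sum_l|b_l|^2\sigma_{k-2}(\mu|l)}{\sigma_{k-1}(\mu)}$$
is positive. Expanding principal minors gives, for all $q>0$,
\begin{equation}\label{eqn:minors}
\sigma_k(\lambda)=\sigma_k(\mu,s-q_0),\qquad\sigma_{k-1}\Big(\mbox{diag}(\mu)-\frac{bb^\star}q\Big)=\Big(1-\frac{q_0}q\Big)\,\sigma_{k-1}(\mu).
\end{equation}

{\bf Step 3: a splitting that lowers the trace.} Let $0<q<q_0$ and $L>1$. We split $(a,\mbox{Id})$ with the weights $L/(L+1)$ and $1/(L+1)$, changing only the lower right entries of the two matrices. These entries are
$$q\ \mbox{ in }a_1,\qquad 1/L\ \mbox{ in }g_1,\qquad(L+1)s-Lq\ \mbox{ in }a_2,\qquad L\ \mbox{ in }g_2.$$
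As $L\to\infty$, $d-1$ of the roots of $\det(a_1-tg_1)$ converge to the eigenvalues of $\mbox{diag}(\mu)-bb^\star/q$. By (\ref{eqn:minors}), the vector of these eigenvalues is not in $\overline\Gamma_{k-1}$, hence not in $S'$. So $a_1\notin S(g_1)$ for large $L$, and stability gives $a_2\in S(g_2)$.

The eigenvalues of $a_2$ with respect to $g_2$ converge to $(\mu,s-q)$, which therefore lies in $S$. Letting $q\to q_0$, we get $(\mu,s-q_0)\in S$. By (\ref{eqn:minors}), this vector lies in $\Xi$. Its trace is $\sigma_1(\lambda)-q_0$, which contradicts the choice of $\lambda$.
\end{proof}

\subsection{Oscillating metrics}

Let $d\geq m$, and let $\mathcal O$ be the open set of pairs with $a\notin\overline P_m(g)$. Let $Q$ be the open unit cube in $\C^d$. We call a pair $(a,g)$ {\bf breakable} if there are compact sets of pairs $\mathcal K\subset\mathcal O$ and $\mathcal L$ with the following property. For every $\eta>0$, there are $v,\phi\in C_c^\infty(Q)$ such that
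$$(a+\ddb v,\ g+\ddb\phi)$$
lies in $\mathcal L$ everywhere, and in $\mathcal K$ outside a set of volume $<\eta$.

Every bounded open set can be filled, up to an arbitrarily small volume, by finitely many disjoint cubes. After rescaling, we see that $Q$ may be replaced by any bounded open set, with the same $\mathcal K$ and $\mathcal L$. In particular, breakability is invariant under $GL_d(\C)$, so it only depends on $\lambda(a,g)$. It is an open property. Indeed, after slightly enlarging $\mathcal K$ and $\mathcal L$, the same $v,\phi$ work for all pairs close to $(a,g)$, and even for all fields of such pairs.

\begin{Lem}\label{Lem:breakable} Every pair with $a\notin\overline G_m(g)$ is breakable.
\end{Lem}

\begin{proof} Let $S$ be the closed symmetric set of eigenvalue vectors of the pairs that are not breakable. The pairs in $\mathcal O$ are breakable, so $S\subset\overline P_m$. The set $\mathcal O$ is preserved by multiplying $a$ by a positive number and by subtracting a semi-positive form from $a$. So $S$ has property (a). By Proposition \ref{Prop:stable}, it suffices to show that $(a,g)$ is breakable whenever both endpoints of a splitting are.

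Write $a_1-a_2=s\,i\xi\wedge\bar\xi$ and $g_1-g_2=t\,i\xi\wedge\bar\xi$. Choose a smooth $1$-periodic function $p$ with $-w\leq p''\leq1-w$, such that $p''$ equals $1-w$ or $-w$ on open intervals of total length close to $1$ in each period. Let $0\leq\zeta\leq1$ be a cut-off function in $C_c^\infty(Q)$, equal to $1$ on most of $Q$. Put $f_N=N^{-2}\zeta\,p(2N\,\mbox{Re}\,\xi)$. Then
$$\ddb f_N=\zeta\,p''(2N\,\mbox{Re}\,\xi)\,i\xi\wedge\bar\xi+O(1/N).$$
For large $N$, the pair $(a+s\,\ddb f_N,\,g+t\,\ddb f_N)$ stays in a fixed compact neighbourhood of the segment joining the endpoints. It equals one of the endpoints on two open sets whose union has almost full volume. On these two sets, we add the compactly supported perturbations given by the breakability of the endpoints.
\end{proof}

\begin{Cor}\label{Cor:oscillation} Let $D$ be a relatively compact open subset of a K\"ahler manifold of dimension $d\geq m$, with metric $\omega$. Let $a$ be a continuous real $(1,1)$-form with $a\notin\overline G_m(\omega)$ at every point of $\overline D$. There is $\Lambda\geq1$ such that, for every $\eta>0$, there are $v,\phi\in C_c^\infty(D)$ with
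$$\Lambda^{-1}\omega\leq\omega+\ddb\phi\leq\Lambda\omega,\qquad\ddb v\leq\Lambda\omega,$$
and $a+\ddb v\notin\overline P_m(\omega+\ddb\phi)$ on $D$ outside a set of volume $<\eta$.
\end{Cor}

\begin{proof} Cover $\overline D$ by finitely many coordinate patches. By Lemma \ref{Lem:breakable}, we can choose them so small that, on each of them, $(a,\omega)$ is close enough to a constant breakable pair for the perturbations of that pair to work. This determines $\Lambda$. Fill $D$, up to a small volume, by finitely many disjoint coordinate cubes, each contained in a patch. Then perturb on each cube.
\end{proof}

\subsection{Supersolutions on a singular subvariety}

We again use the notation of $\S$\ref{subsection:subvarieties}.

\begin{Lem}\label{Lem:supersolution} Let $V$ be irreducible of dimension $d\geq1$. Let $\chi$ and $\Omega$ be closed $C^\infty$ real forms on $X$, of bidegrees $(1,1)$ and $(d-1,d-1)$. Suppose that $\int_V\chi\wedge\Omega<0$ and that $C^{-1}\omega^{d-1}\leq\Omega\leq C\omega^{d-1}$ on $V^\circ$ for some $C>0$. Then there are $w_1,w_2\in C^\infty(V^\circ)$ such that:

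(a)\, $(\chi+\ddb w_1)\wedge\Omega<0$ on $V^\circ$;

(b)\, $D=\{w_1<w_2\}$ is relatively compact in $V^\circ$, and $(\chi+\ddb w_2)\wedge\omega^{d-1}<0$ on $V^\circ\setminus D$;

(c)\, $\min(w_1,w_2)$ has compact sublevel sets.
\end{Lem}

\begin{proof} On $V^\circ$, put $Pw=\ddb w\wedge\Omega/\omega^d$ and $f=\chi\wedge\Omega/\omega^d$. The function $f$ is bounded and has negative integral. Let $h=(-\psi)^{1/2}$, which has compact sublevel sets. By (\ref{eqn:theta}),
$$\ddb h\leq\frac12\,\omega-\frac14\,(-\psi)^{-3/2}\,i\partial\psi\wedge\bar\partial\psi.$$
Since $\pi^\star\omega$ is bounded by a multiple of $\theta$, the local shape of $\psi$ shows that $|\partial\psi|_\omega$ grows faster than every power of $|\psi|$ near $E$. So $Ph$ is bounded above by a constant $A$, and both $Ph$ and $\ddb h\wedge\omega^{d-1}/\omega^d$ tend to $-\infty$ along $E$.

Fix $\eps>0$ with $\int_V(f+\eps A)\,\omega^d<0$. Choose $\zeta\in C_c^\infty(V^\circ)$, $0\leq\zeta\leq1$, such that $f+\eps Ph<0$ on $\{\zeta<1\}$ and $\int_V\zeta(f+\eps A)\,\omega^d<0$. There is $c>0$ such that $f_0=\zeta(f+\eps A+c)$ has zero integral. Then
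$$f+\eps Ph-f_0=(1-\zeta)(f+\eps Ph)+\zeta(\eps Ph-\eps A-c)<0.$$

We claim that $Pw_0=-f_0$ has a bounded smooth solution on $V^\circ$. For $0<\delta\leq1$, the form $\Omega_\delta=\pi^\star\Omega+\delta\theta^{d-1}$ is closed and positive definite on the connected manifold $M$. So we can solve $\ddb w^\delta\wedge\Omega_\delta=-f_0\,\pi^\star\omega^d$ on $M$. Normalise $w^\delta$ to have mean zero on a fixed connected smooth domain $D_0\Subset V^\circ$ containing the support of $f_0$. The identity
$$\int_Mi\partial w^\delta\wedge\bar\partial w^\delta\wedge\Omega_\delta=\int_{D_0}w^\delta f_0\,\omega^d$$
and the Poincar\'e inequality bound $w^\delta$ in $W^{1,2}(D_0)$, uniformly in $\delta$. Interior elliptic estimates then bound it on the support of $f_0$, and the maximum principle extends this bound to $M$. A subsequence converges smoothly on compact subsets of $V^\circ$ as $\delta\to0$. This proves the claim.

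Set $w_1=w_0+\eps h$, which satisfies (a), and $w_2=\eps h/2+B$. The inequality in (b) holds outside a compact subset of $V^\circ$. We take the constant $B$ so large that $w_1<w_2$ on that subset. Since $w_0$ is bounded, $D$ is relatively compact and (c) holds.
\end{proof}

\subsection{End of the proofs}\label{subsection:end}

\begin{The}\label{The:necessity} Suppose that $\alpha$ is $m$-positive with respect to $\kappa$, and let $\omega\in\kappa$ be a K\"ahler metric. Then $\alpha+t\kappa$ is $G_m$-positive with respect to $\omega$ for every $t>0$.
\end{The}

\begin{proof} Fix a $C^\infty$ form $\chi\in\alpha$, and let $\eps>0$ be as in Definition \ref{Def:main}(ii). Suppose that the infimum $t_0$ of the $t>0$ for which $\alpha+t\kappa$ is $G_m$-positive is not zero.

\vspace{1ex}

{\bf Step 1: a destabilising subvariety.} The class $\beta=\alpha+t_0\kappa$ is a limit of $G_m$-positive classes. By openness, it is not $G_m$-positive itself. So the numbers (\ref{eqn:numerical}) for $\beta$ are non-negative, and Theorem \ref{The:nef-to-positive} shows that one of them vanishes, for some $V$ of dimension $d\geq m$. Let $j\in\{1,\dots,d-m+1\}$ be minimal with $\int_V\beta^j\kappa^{d-j}=0$. Then
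$$\int_V\alpha\,\beta^{j-1}\kappa^{d-j}=-t_0\int_V\beta^{j-1}\kappa^{d-j+1}<0.$$
Choose a form $b\in G_m(\omega)$ in the class $\beta+t\kappa$, with $t>0$ so small that $\Omega=b^{j-1}\wedge\omega^{d-j}$ satisfies $\int_V\chi\wedge\Omega<0$.

The restrictions of $b$ to the $d$-planes tangent to $X$ have eigenvalues in a compact subset of $\Gamma_{d-m+1}\subset\Gamma_j$. By (F4), Lemma \ref{Lem:supersolution} applies and gives $w_1$, $w_2$ and $D$. Again by (F4), the form $\chi+\ddb w_1$ lies outside $\overline\Gamma_j(\omega)$, hence outside $\overline G_m(\omega)$, at every point of $V^\circ$.

\vspace{1ex}

{\bf Step 2: the test metric.} Apply Corollary \ref{Cor:oscillation} to $\chi+\ddb w_1$ on $D$. It gives $\Lambda$ and then, for each $\eta>0$, functions $v,\phi\in C_c^\infty(D)$. The set
$$\mathcal B=\{x\in D\mid\chi+\ddb(w_1+v)\in\overline P_m(\omega+\ddb\phi)\mbox{ at }x\}$$
has volume $<\eta$.

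The metric $\omega_{|V^\circ}+\ddb\phi$ is the restriction of a K\"ahler metric $\omega'\in\kappa$ on $X$. This is clear if $V=X$. Otherwise, extend $\phi$ to a smooth function on $X$ vanishing near $Z_V$. By Lemma \ref{Lem:normal} with $m=1$, we have $\omega+\ddb(\phi+N\rho_V)>0$ on a neighbourhood $U$ of $V$ for large $N$. By [DPa04, Lemma 2.1], there is $\psi_V\in C^\infty(X\setminus V)$ that tends to $-\infty$ along $V$ and satisfies $\omega+\ddb\psi_V>0$. For a large constant $B$, the regularised maximum of $\psi_V+B$ and of $\phi+N\rho_V$ (the latter taken on a smaller neighbourhood of $V$) is a potential for $\omega'$.

By hypothesis, there is $u\in C^\infty(X)$ with $\chi-\eps\omega'+\ddb u\in P_m(\omega')$. From now on we work on $V^\circ$, where the restricted forms satisfy the same condition.

\vspace{1ex}

{\bf Step 3: contact points.} Put $w=\min(w_1,w_2)+v$. Let $q$ be a local smooth function with $\ddb q\leq\eps\omega'$, and suppose that $u-w-q$ has a local maximum at $x$. We claim that $x\in\mathcal B$.

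If $x\notin D$, then $v$ and $\phi$ vanish near $x$. So $w\leq w_2$ near $x$, with equality at $x$, and $u-w_2-q$ also has a local maximum there. Hence $\chi+\ddb w_2\geq\chi-\eps\omega'+\ddb u$ at $x$. The right-hand side has positive trace with respect to $\omega'=\omega$, which contradicts Lemma \ref{Lem:supersolution}(b).

Thus $x\in D$ and $w=w_1+v$ near $x$. The same comparison gives $\chi+\ddb(w_1+v)\in P_m(\omega')$ at $x$, which proves the claim.

\vspace{1ex}

{\bf Step 4: the contact set is not small.} We use the Alexandrov-Bakelman-Pucci argument. All the constants below are independent of $\eta$. By Lemma \ref{Lem:supersolution}(c), $u-w$ attains its maximum at some $x_0\in V^\circ$, and $x_0\in D$ by Step 3. Since $\overline D$ is compact, $x_0$ is the centre of a coordinate ball $\{|z|\leq r_0\}\subset V^\circ$ of fixed radius on which $\omega$ is uniformly equivalent to the Euclidean metric. Fix $\eps_1>0$ with $\eps_1\ddb|z|^2\leq\eps\Lambda^{-1}\omega$ on this ball, and set $f=u-w-\eps_1|z|^2$.

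Let $\ell$ be a real linear form of norm $<\eps_1r_0$. Then $f-\ell$ is larger at the centre than anywhere on the boundary, so it has an interior maximum. By Step 3, this maximum lies in $\mathcal B$, where $f$ is smooth. Consequently, $df$ maps the set
$$\mathcal B'=\{x\in\mathcal B\mid|z|<r_0\mbox{ and the real Hessian of $f$ is $\leq0$ at }x\}$$
onto a set containing the ball of radius $\eps_1r_0$.

On $D$, the trace of $\chi+\ddb u$ with respect to $\omega'$ is positive, $\ddb w\leq C\omega$ and $\Lambda^{-1}\omega\leq\omega'\leq\Lambda\omega$. So the $\omega'$-trace of $\ddb f$ is bounded below. On $\mathcal B'$, we have $\ddb f\leq0$, so its Euclidean trace is bounded below too. Being negative semi-definite, the real Hessian of $f$ is therefore bounded on $\mathcal B'$. The area formula gives $\mbox{Vol}(\mathcal B')\geq c$ for a constant $c>0$. Taking $\eta<c$, we reach a contradiction.
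\end{proof}

\noindent{\it Proof of Theorem \ref{The:main}.} By Corollary \ref{Cor:ii-v}, only (i)$\implies$(iv) remains. If $\eps$ is as in Definition \ref{Def:main}(ii), then $\alpha-(\eps/2)\kappa$ is still $m$-positive with respect to $\kappa$. Apply Theorem \ref{The:necessity} to this class with $t=\eps/2$. \hfill$\Box$

\vspace{2ex}

\noindent{\it Proof of Corollary \ref{Cor:Hessian}.} A solution gives (iv), hence (\ref{eqn:numerical}). Conversely, (v) allows us to apply Theorem \ref{The:Hessian}, and integration shows that $B=1$. \hfill$\Box$

\vspace{2ex}

\noindent{\it Proof of Corollary \ref{Cor:vanishing}.} By (v), the class $\alpha$ is $m$-positive with respect to every K\"ahler metric $\omega\in\kappa$. It is proved in [DP25a] that, on a compact K\"ahler manifold, $H^{n,l}(X,L)=0$ for $l\geq m$ whenever $L$ has an $m$-positive curvature form. This gives (a). It is also proved there that, in a class containing an $m$-positive form, the potentials of $m$-semi-positive currents are decreasing limits of smooth potentials of $m$-semi-positive forms. This gives (b). \hfill$\Box$

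\vspace{2ex}

\noindent{\it Proof of Corollary \ref{Cor:dependence}.} Let $\omega_0$ be a flat metric, $\kappa=[\omega_0]$ and $k=n-m+1\geq2$. Let $a$ be a constant form with eigenvalues $(-1,x,\dots,x)$, where $1<(m-1)x<k$. Then $a\in P_m(\omega_0)$. However,
$$\sigma_k(-1,x,\dots,x)=\binom{n-1}{k-1}x^{k-1}\Big(\frac{(m-1)x}k-1\Big)<0,$$
so $\alpha=[a]$ satisfies $\int_X\alpha^k\kappa^{n-k}<0$. If $\alpha$ were $m$-positive with respect to every K\"ahler metric in $\kappa$, then $\alpha+\eps\kappa$ would satisfy (i), hence (\ref{eqn:numerical}), for all $\eps>0$. Letting $\eps\to0$ gives a contradiction. \hfill$\Box$

\section{Appendix}\label{section:Appendix}

We prove the lemma used in Step 2 of the proof of Theorem \ref{The:nef-to-positive}. The method is that of B\l{}ocki and Ko\l{}odziej [BK07], in the form given to it by Chen [Che21].

\begin{Lem}\label{Lem:regularisation} Let $(M,\omega)$ be a compact K\"ahler manifold of pure dimension $d\geq m$, let $\chi$ be a closed $C^\infty$ real $(1,1)$-form and let $u$ be quasi-plurisubharmonic. Suppose that $T=\chi+\ddb u\geq-C\omega$, with $C\geq0$, and that $T_{ac}\in\overline G_m(\omega)$ almost everywhere. Let $\eps>0$.

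There exist a finite open cover $(B_l)$ of $M$, a constant $\nu>0$, a nowhere dense analytic set $\Sigma$ and, for all small $r>0$, smooth functions $f_{l,r}$ defined near $\overline B_l$, such that:

(a)\, on $B_l$, the form $\chi+\eps\omega+\ddb f_{l,r}$ lies in $\overline G_m(\omega)$ and is $\geq-C\omega$;

(b)\, if $x\in\partial B_l$ and $f_{l,r}(x)\geq\nu\log r$, then $f_{p,r}(x)>f_{l,r}(x)$ for some $p$ with $x\in B_p$;

(c)\, for every compact set $K\subset M\setminus\Sigma$, we have $f_{l,r}\geq(\nu/3)\log r$ on $K\cap\overline B_l$ when $r$ is small enough.
\end{Lem}

\begin{proof} We may assume that $u\leq0$. Fix $\eta>0$ with $(2C+1)\eta\leq\eps/2$. Choose finitely many charts $z^l$, each defined near the closed ball $\{|z^l|\leq3\}$, such that the sets $B'_l=\{|z^l|<1\}$ cover $M$. We take them so small that there are constant forms $\omega_l,\chi_l$ with
$$\omega_l\leq\omega\leq(1+\eta)\omega_l,\qquad\chi_l-\eta\omega_l\leq\chi\leq\chi_l$$
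on the chart. Put $B_l=\{|z^l|<2\}$. Let $u_{l,r}$ be the convolution of $u$, in the chart $z^l$, with a standard kernel supported in the ball of radius $r$. Choose smooth functions $-1\leq g_l\leq0$ with $g_l=0$ on $B'_l$ and $g_l=-1$ on $\partial B_l$. Fix $\gamma>0$ with $\gamma\,\ddb g_l\geq-(\eps/2)\omega$ on $B_l$, and set
$$f_{l,r}=u_{l,r}+\gamma g_l.$$

{\bf Proof of (a).} The current $S=\chi_l+C\eta\omega_l+\ddb u$ is $\geq T+C(\omega-\omega_l)\geq-C\omega_l$. So its singular part is semi-positive. By Lemma \ref{Lem:metric}(b), $S_{ac}\in\overline G_m(\omega_l)$ almost everywhere. Since $\omega_l$ is constant and the cone is convex, the convolution $S_r=\chi_l+C\eta\omega_l+\ddb u_{l,r}$ lies in $\overline G_m(\omega_l)$ and is $\geq-C\omega_l$.

Apply Lemma \ref{Lem:metric}(b) again, with $g=(1+\eta)\omega_l$ and $g'=\omega$. We get $S_r+C\eta\omega\in\overline G_m(\omega)$. Since $\chi+\eps\omega+\ddb f_{l,r}\geq S_r+C\eta\omega$, this proves (a).

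\vspace{1ex}

{\bf Two estimates.} Fix $A>0$ such that $u+A|z^l|^2$ is plurisubharmonic on every chart. For $x\in\overline B_l$ and $0<r<1$, put
$$\widehat u_l(x,r)=\sup_{|z^l-z^l(x)|<r}\big(u+A|z^l-z^l(x)|^2\big)\leq A,\qquad s_l(x,r)=\frac{A-\widehat u_l(x,r)}{|\log r|}.$$
The function $\widehat u_l$ is convex and non-decreasing in $\log r$, and lower semi-continuous in $x$. So $s_l$ is upper semi-continuous in $x$, and it decreases to the Lelong number of $u$ at $x$ as $r\searrow0$. Moreover,
\begin{equation}\label{eqn:slope}
\widehat u_l(x,r)-\widehat u_l(x,r')\leq s_l(x,r)\log(r/r'),\qquad r'<r.
\end{equation}
The function $\widehat u_l(x,2r)-u-A|z^l-z^l(x)|^2$ is non-negative and superharmonic on the ball of radius $2r$ about $x$. Apply the mean value inequality to it on the balls of radius $3r/2$ centred at distance $<r/2$ from $x$. All of them contain the ball of radius $r$ about $x$. We obtain a constant $C_1$, depending only on the kernel, such that
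\begin{equation}\label{eqn:Harnack}
\widehat u_l(x,r)\geq u_{l,r}(x)\geq\widehat u_l(x,2r)-C_1\big(\widehat u_l(x,2r)-\widehat u_l(x,r/2)\big)-Ar^2.
\end{equation}

{\bf Proof of (b).} There is $L\geq2$ such that, for $x\in\overline B_l\cap\overline B_p$ and small $r$, the balls of radii $r/2$ and $2r$ about $x$ in the chart $z^p$ lie between those of radii $r/L$ and $Lr$ in the chart $z^l$. Fix $\nu>0$ with $4(C_1+1)\nu\log L<\gamma$.

Let $x\in\partial B_l$ satisfy $f_{l,r}(x)\geq\nu\log r$, and choose $p$ with $x\in B'_p$. Then $\widehat u_l(x,Lr)\geq\nu\log r$, so $s_l(x,Lr)\leq2\nu$ for small $r$, uniformly in $x$. By (\ref{eqn:slope}),
$$\widehat u_l(x,Lr)-\widehat u_l(x,r/L)\leq4\nu\log L.$$
Up to errors $O(r^2)$, both $\widehat u_p(x,r/2)$ and $\widehat u_p(x,2r)$ lie between $\widehat u_l(x,r/L)$ and $\widehat u_l(x,Lr)$. So (\ref{eqn:Harnack}) gives, for small $r$,
$$f_{p,r}(x)=u_{p,r}(x)\geq u_{l,r}(x)-4(C_1+1)\nu\log L-O(r^2)>u_{l,r}(x)-\gamma=f_{l,r}(x).$$

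{\bf Proof of (c).} Let $\Sigma$ be the set where the Lelong number of $u$ is $\geq\nu/4$. It is analytic and nowhere dense by Siu's theorem [Siu74]. If $K$ is compact and misses $\Sigma$, upper semi-continuity and monotonicity give $s_l(x,2r)<\nu/4$ on $K\cap\overline B_l$ for small $r$. By (\ref{eqn:slope}) and (\ref{eqn:Harnack}), $f_{l,r}\geq(\nu/4)\log r-O(1)$ on this set. This proves (c).
\end{proof}

\vspace{3ex}

\noindent{\bf References.}

{\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{1ex}

[BK07]\, Z. B\l{}ocki, S. Ko\l{}odziej --- {\it On regularization of plurisubharmonic functions on manifolds} --- Proc. Amer. Math. Soc. {\bf 135} (2007), 2089--2093.

[Che21]\, G. Chen --- {\it The $J$-equation and the supercritical deformed Hermitian-Yang-Mills equation} --- Invent. Math. {\bf 225} (2021), 529--602.

[Chi16]\, I. Chiose --- {\it The K\"ahler rank of compact complex manifolds} --- J. Geom. Anal. {\bf 26} (2016), 603--615.

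[CNS85]\, L. Caffarelli, L. Nirenberg, J. Spruck --- {\it The Dirichlet problem for nonlinear second order elliptic equations, III} --- Acta Math. {\bf 155} (1985), 261--301.

[CNX26]\, G. Chen, S. Nie, Y. Xu --- {\it A numerical criterion for complex Hessian type equations on projective manifolds} --- preprint (2026).

[DaP21]\, V. Datar, V. P. Pingali --- {\it A numerical criterion for generalised Monge-Amp\`ere equations on projective manifolds} --- Geom. Funct. Anal. {\bf 31} (2021), 767--814.

[Dem97]\, J.-P. Demailly --- {\it Complex Analytic and Differential Geometry} --- online book.

[Die06]\, N. Q. Dieu --- {\it $q$-plurisubharmonicity and $q$-pseudoconvexity in $\C^n$} --- Publ. Mat. {\bf 50} (2006), 349--369.

[Din22]\, S. Dinew --- {\it $m$-subharmonic and $m$-plurisubharmonic functions: on two problems of Sadullaev} --- Ann. Fac. Sci. Toulouse Math. {\bf 31} (2022), 995--1009.

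[DK17]\, S. Dinew, S. Ko\l{}odziej --- {\it Liouville and Calabi-Yau type theorems for complex Hessian equations} --- Amer. J. Math. {\bf 139} (2017), 403--415.

[DP25a]\, S. Dinew, D. Popovici --- {\it $m$-Positivity and Regularisation} --- arXiv preprint (2025).

[DP25b]\, S. Dinew, D. Popovici --- {\it $m$-Pseudo-effectivity and a Monge-Amp\`ere-Type Equation for Forms of Positive Degree} --- arXiv:2510.27362.

[DPa04]\, J.-P. Demailly, M. P\u{a}un --- {\it Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold} --- Ann. of Math. {\bf 159} (2004), 1247--1274.

[FYZ26]\, J. Fu, S.-T. Yau, D. Zhang --- {\it A numerical criterion for the $2$-Hessian equation on compact K\"ahler manifolds} --- preprint (2026).

[Gar59]\, L. G\aa rding --- {\it An inequality for hyperbolic polynomials} --- J. Math. Mech. {\bf 8} (1959), 957--965.

[HL13]\, F. R. Harvey, H. B. Lawson --- {\it $p$-convexity, $p$-plurisubharmonicity and the Levi problem} --- Indiana Univ. Math. J. {\bf 62} (2013), 149--169.

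[Lam99]\, A. Lamari --- {\it Courants k\"ahl\'eriens et surfaces compactes} --- Ann. Inst. Fourier {\bf 49} (1999), 263--285.

[MS03]\, S. M\"uller, V. \v{S}ver\'ak --- {\it Convex integration for Lipschitz mappings and counterexamples to regularity} --- Ann. of Math. {\bf 157} (2003), 715--742.

[Mur24]\, R. Murakami --- {\it Numerical criteria on the complex Hessian quotient equations with the Calabi symmetry} --- arXiv preprint (2024).

[Pop16]\, D. Popovici --- {\it Sufficient bigness criterion for differences of two nef classes} --- Math. Ann. {\bf 364} (2016), 649--655.

[Siu74]\, Y.-T. Siu --- {\it Analyticity of sets associated to Lelong numbers and the extension of closed positive currents} --- Invent. Math. {\bf 27} (1974), 53--156.

[Son20]\, J. Song --- {\it Nakai-Moishezon criterions for complex Hessian equations} --- arXiv:2012.07956.

[Sze18]\, G. Sz\'ekelyhidi --- {\it Fully non-linear elliptic equations on compact Hermitian manifolds} --- J. Differential Geom. {\bf 109} (2018), 337--378.

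[TW17]\, V. Tosatti, B. Weinkove --- {\it The Monge-Amp\`ere equation for $(n-1)$-plurisubharmonic functions on a compact K\"ahler manifold} --- J. Amer. Math. Soc. {\bf 30} (2017), 311--346.

[Ver10]\, M. Verbitsky --- {\it Plurisubharmonic functions in calibrated geometry and $q$-convexity} --- Math. Z. {\bf 264} (2010), 939--957.

[Xia21]\, J. Xiao --- {\it Hodge-index type inequalities, hyperbolic polynomials, and complex Hessian equations} --- Int. Math. Res. Not. (2021).

}

\end{document}
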